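\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cum}{\operatorname{Cum}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Gaussian and stable local limit theorems for Weyl chamber flows and application to products of linear forms}
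\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the local limit theorem for H\"older observables of Weyl chamber flows on $G/\Gamma$, where $G$ is simple of real rank at least two. No aperiodicity hypothesis is needed. The method uses no transfer operator and allows discontinuous and heavy-tailed observables. For sums over the points of a random lattice in $\R^n$, $n\ge3$, it gives Gaussian and multivariate stable local limit theorems, and stable local large deviations.
\end{abstract}

\section{Introduction}
\label{sec-intro}

Local limit theorems (LLT) for uniformly expanding and hyperbolic systems are classical; see Guivarc'h and Hardy~\cite{GH88} for Gaussian limits and Aaronson and Denker~\cite{AD01} for stable limits. Melbourne and Terhesiu~\cite{MT22} added stable local large deviations (LLD), extending the i.i.d.\ estimates of~\cite{Berger19,CD19}. The LLT and LLD together lead to local limit theorems for intermittent maps and flows~\cite{MPT}. All of these results rest on a spectral gap for a transfer operator. Very recently, Dong and Qiao~\cite{DQ} obtained the Gaussian LLT for smooth observables of nilmanifold automorphisms and, under arithmetic hypotheses, of one-parameter partially hyperbolic flows on compact homogeneous spaces.

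This paper has two aims. First, in Theorem~\ref{thm-holder}, we prove the LLT for Weyl chamber flows. These are actions of $\R^k$ with $k\ge2$, and their central limit theorem is due to Bj\"orklund and Gorodnik~\cite{BG20}. Second, in Theorems~\ref{thm-lattice} and~\ref{thm-lld}, we prove Gaussian and stable LLT and stable LLD for the observables that record small values of a product of $n\ge3$ linear forms. For $n=2$ such values are governed by the Gauss map, a basic example in~\cite{AD01,MT22}.

The difficulty in higher rank is that the action has zero entropy. An integral over a region of volume $N^k$ is essentially determined by $O(N)$ digits of the initial point, so it cannot be cut into order $N^k$ almost independent pieces. The method of moments gives the global limit law, but does not reach bounded windows.

We begin with the setting. Let $G$ be a connected simple Lie group with finite centre, Lie algebra $\fg$ and real rank $k\ge2$. Let $\Gamma$ be a lattice in $G$, not necessarily cocompact, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. Fix a Cartan subspace $\fa\subset\fg$, so $\dim\fa=k$, and a Lebesgue measure $E\mapsto|E|$ on $\fa$. The \emph{Weyl chamber flow} is the action on $X$ of the elements $T_t=\exp t$, $t\in\fa$. By roots we mean restricted roots of $\fa$.

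\begin{defn} \label{def-adm}
A compact convex set $\Omega\subset\fa$ with nonempty interior is \emph{admissible} if there are linearly independent roots $\chi_1,\dots,\chi_k$ with commuting nonzero root vectors $U_1,\dots,U_k$, and a point $t_*\in\partial\Omega$, such that $\Omega$ has a unique supporting hyperplane at $t_*$ and its outer normal is $\sum_i\nu_i\chi_i$ with all $\nu_i>0$.
\end{defn}

\begin{rmk} \label{rmk-adm}
Every convex body with $C^1$ boundary is admissible. Since all normals occur, it is enough to find the roots. Let $\chi_1$ be the highest root. By irreducibility, the roots not orthogonal to $\chi_1$ span $\fa^*$, so we can complete $\chi_1$ to a basis by roots with $\langle\chi_i,\chi_1^\vee\rangle=1$. The only root $\chi$ with $\langle\chi,\chi_1^\vee\rangle\ge2$ is $\chi_1$. Hence no sum $\chi_i+\chi_j$, $i\ne j$, is a root or zero, and the root vectors commute.

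For $G=\SL_n(\R)$, let $\fa=\{\operatorname{diag}(t^1,\dots,t^n):\sum t^i=0\}$. Then $t^1=\frac1n\sum_{j>1}(t^1-t^j)$, so the simplex $\{\min_i t^i\ge-1\}$ and the cube $\{0\le t^1,\dots,t^{n-1}\le1\}$ are admissible. Some special polytopes are not, for instance the hexagon $\{\max|t^i-t^j|\le1\}$ when $n=3$.
\end{rmk}

For $x\in\R^d$ and $h>0$, write $\Pi_h(x)=x+(-h,h]^d$.

\begin{thm} \label{thm-holder}
Let $\Omega$ be admissible. Let $v:X\to\R^d$ be bounded with mean zero, and suppose that $|v(\exp(Y)z)-v(z)|\le C|Y|^\gamma$ for some $C>0$, $\gamma\in(0,1]$ and all $Y\in\fg$, $z\in X$. Assume that
$\Sigma=\int_\fa\int_X v\,(v\circ T_t)^{\mathsf T}\,d\mu\,dt$
is positive definite. Set $S_N=\int_{N\Omega}v\circ T_t\,dt$, and let $\rho$ be the centred Gaussian density with covariance $|\Omega|\Sigma$. Then for every $h>0$,
\[
\lim_{N\to\infty}\,\sup_{x\in\R^d}\Big|N^{kd/2}\mu\big(S_N\in\Pi_h(x)\big)-(2h)^d\rho(N^{-k/2}x)\Big|=0.
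\]
Moreover, for all $h,A>0$ there is a constant $C>0$ such that
\[
\mu\big(S_N\in\Pi_h(x)\big)\le CN^{-kd/2}(1+N^{-k/2}|x|)^{-A}
\quad\text{for all $N\ge1$, $x\in\R^d$.}
\]
\end{thm}

Next, take $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$ with $n\ge3$, so $k=n-1$ and points $z\in X$ are unimodular lattices in $\R^n$. We use the measure $dt^1\cdots dt^{n-1}$ on $\fa$. A pair $\pm w\in\R^n$ with nonzero coordinates is described by
\begin{itemize}
\item the product $q(w)=|w_1\cdots w_n|$;
\item the pattern of signs $\varsigma(w)\in\{\pm1\}^n/\pm$;
\item the time $t(w)\in\fa$ at which all coordinates of $T_{t(w)}w$ have equal modulus.
\end{itemize}
On the set of pairs $(q,\varsigma)$, let $\lambda$ be $\zeta(n)^{-1}$ times the product of Lebesgue measure and counting measure. Let $V(q,\varsigma)\in\R^d$ be measurable and zero for $q$ large. We suppose that for some $C>0$, $\gamma\in(0,1]$,
\begin{equation} \label{eq-V}
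\int\min\{1,|V(rq,\varsigma)-V(q,\varsigma)|\}\,d\lambda\le C|r-1|^\gamma
\quad\text{for all $r\in[\tfrac12,2]$.}
\end{equation}
This permits jumps and power singularities. Write $V(w)=V(q(w),\varsigma(w))$ and
\[
S_N(z)=\sum_{w}V(w)\,1_{N\Omega}(t(w)),
\]
where the sum is over pairs $\pm w$ of primitive vectors of $z$ with nonzero coordinates. We consider two cases.

\vspace{1ex}\noindent
\emph{Gaussian case.} Here $V\in L^2(\lambda)$ and $\Sigma=\int VV^{\mathsf T}d\lambda$ is positive definite. Set
\[
a_N=N^{k/2},\qquad b_N=|N\Omega|\int V\,d\lambda,\qquad \psi(s)=\tfrac12 s\cdot\Sigma s.
\]

\noindent
\emph{Stable case.} Here $V$ is regularly varying with index $-\alpha$, $\alpha\in(0,2)$, and nondegenerate. That is, $r\mapsto\lambda(|V|>r)$ is regularly varying with index $-\alpha$, and the law of $V/|V|$ given $|V|>r$ converges as $r\to\infty$ to a measure $\sigma$ whose support spans $\R^d$. Choose $a_N$ continuous and strictly increasing with $N^k\lambda(|V|>a_N)\to1$. Set
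\[
b_N=|N\Omega|\int V1_{\{|V|\le a_N\}}\,d\lambda,\qquad
\psi(s)=\int\big(1-e^{is\cdot x}+is\cdot x\,1_{\{|x|\le1\}}\big)\,d\Lambda(x),
\]
where $\Lambda$ is the measure $\alpha r^{-\alpha-1}dr\,d\sigma$ in polar coordinates.

\vspace{1ex}
In both cases, let $\rho$ be the density with characteristic function $e^{-|\Omega|\psi}$.

\begin{thm} \label{thm-lattice}
Let $\Omega$ be admissible, and let $V$ be as in either case above.
\begin{itemize}
\item[(a)] If $\lambda(s\cdot V\notin2\pi\Z)>0$ for all $s\ne0$, then for every $h>0$,
\begin{equation} \label{eq-llt}
\lim_{N\to\infty}\,\sup_{x\in\R^d}\Big|a_N^d\,\mu\big(S_N-b_N\in\Pi_h(x)\big)-(2h)^d\rho(x/a_N)\Big|=0.
\end{equation}
\item[(b)] If $V$ is $\Z^d$-valued and $\lambda(s\cdot V\notin2\pi\Z)>0$ for all $s\notin2\pi\Z^d$, then
\begin{equation} \label{eq-lltZ}
\lim_{N\to\infty}\,\sup_{x\in\Z^d}\Big|a_N^d\,\mu(S_N=x)-\rho\big((x-b_N)/a_N\big)\Big|=0.
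\end{equation}
\end{itemize}
\end{thm}

The conditions on $s\cdot V$ are necessary: if $s\cdot V\in2\pi\Z$ almost everywhere, then $s\cdot S_N\in2\pi\Z$ almost surely. Taking $V=1_{\{q\le c\}}$ and the simplex in Remark~\ref{rmk-adm} gives the following.

\begin{cor} \label{cor-count}
Let $n\ge3$ and $c>0$. Let $\mathcal N_T(z)$ be the number of pairs $\pm w$ of primitive vectors of $z$ with $0<q(w)\le c$ and $\max_i|w_i|\le Tq(w)^{1/n}$. Set
$m_T=c\,(2n\log T)^{n-1}/(\zeta(n)(n-1)!)$. Then
\[
\lim_{T\to\infty}\,\sup_{j\in\Z}\Big|\sqrt{2\pi m_T}\;\mu(\mathcal N_T=j)-e^{-(j-m_T)^2/(2m_T)}\Big|=0.
\]
In particular, the total variation distance between the law of $\mathcal N_T$ and the Poisson law with mean $m_T$ tends to zero.
\end{cor}

As in~\cite{MT22}, the stable LLD needs no arithmetic condition.

\begin{thm} \label{thm-lld}
Let $\Omega$ be admissible, and let $V$ be as in the stable case. For all $h,\kappa>0$ there is a constant $C>0$ such that for all $N\ge1$, $x\in\R^d$,
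\begin{equation} \label{eq-lld}
\mu\big(S_N-b_N\in\Pi_h(x)\big)\le C\frac{N^k}{a_N^d}\,\lambda(|V|>|x|)\Big(1+\frac{|x|}{a_N}\Big)^\kappa.
\end{equation}
We can take $\kappa=0$ if there are $C',c>0$ such that
\begin{equation} \label{eq-local}
\lambda\big(r<|V|\le(1+\eta)r\big)\le C'\eta^c\lambda(|V|>r)
\quad\text{for all large $r$ and all $\eta\in(0,1)$.}
\end{equation}
\end{thm}

\begin{rmk}
With $\kappa=0$, estimate~\eqref{eq-lld} is the bound of~\cite{MT22} for $N^k$ summands. The form with $\kappa>0$ is the one used in~\cite[Hypothesis~(N2)]{MPT}. For example, let $V=q^{-1/\alpha}1_{\{q\le1\}}V_0(\varsigma)$, where the vectors $V_0(\varsigma)$ span $\R^d$. Then~\eqref{eq-llt} holds, and~\eqref{eq-lld} holds with $\kappa=0$. This includes the Cauchy sums $\sum|w_1\cdots w_n|^{-1}$. We do not treat $\alpha=2$ with infinite variance.
\end{rmk}

\begin{rmk}
It is the local statements that are new. Global Gaussian limits for counts of this kind were obtained for $n\ge9$ in~\cite{BG23a}, and Poisson limits for small values of the product in~\cite{BG23b,DF20}. We derive the global laws that we need by the cumulant method of~\cite{BG20}.
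\end{rmk}

\begin{rmk}
The cancellation in $\int e^{is\cdot S_N}d\mu$ is found along the \emph{boundary} of $N\Omega$. Perturbing $z$ by a root subgroup changes the orbit only in a half-space of $\fa$. We use two families of commuting perturbations, whose half-spaces sweep along a curve in the boundary in opposite directions. The average of $e^{is\cdot S_N}$ over these perturbations is a long product of $2\times2$ contractions, much as in the fast Fourier transform. Each contraction depends on the remaining perturbations, and we remove this dependence by complex interpolation in the manner of Stein~\cite{Stein56}. The use of repeated Cauchy--Schwarz to isolate a mixed difference is borrowed from~\cite{BNS92,Gowers01}.
\end{rmk}

The main estimate on characteristic functions is proved in Section~\ref{sec-decay}. In Section~\ref{sec-llt}, we deduce an abstract LLT and LLD, Theorem~\ref{thm-abs}, and apply it to obtain Theorems~\ref{thm-holder}, \ref{thm-lattice} and~\ref{thm-lld}.

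\paragraph{Notation}
Both $f\ll f'$ and $f=O(f')$ mean that $|f|\le Cf'$. The constants $c,C>0$ may change from line to line. The parameter $N\ge1$ is real.

\section{Decay of characteristic functions}
\label{sec-decay}

In this section, we show that a fixed amount of cancellation at scale $\ell$ near the boundary of $N\Omega$ forces the characteristic function to decay faster than any power of $\ell/N$.

\subsection{Set up}
\label{sec-setup}

Fix an admissible $\Omega$ and the data in Definition~\ref{def-adm}. Identify $\fa$ with $\R^k$ using the coordinates $t_i=\chi_i(t)$, with standard basis $e_1,\dots,e_k$. Inequalities, products and exponentials of vectors are taken coordinatewise, and a scalar added to a vector is added to every coordinate. Set $u(y)=\exp(\sum_iy_iU_i)$ for $y\in\R^k$. Then
\[
u(y+y')=u(y)u(y'),\qquad T_tu(y)=u(e^ty)T_t.
\]
Give $\fg$ the inner product defined by the Cartan involution, and let $\|g\|$ be the operator norm of $\Ad g$. Then $\|g^{-1}\|=\|g\|\ge1$, and
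\begin{equation} \label{eq-norm}
\max\big\{e^{\max_i|t_i|},\,c|y|^{1/2}\big\}\le\|T_tu(y)\|\ll e^{C|t|}(1+|y|)^C.
\end{equation}
Indeed, $\Ad(T_tu(y))$ and $\Ad T_t$ have the same eigenvalues, so $\|T_tu(y)\|\ge\|T_t\|$. It follows that $\|T_tu(y)\|^2\ge\|u(y)\|\ge c|y|$.

We record the geometry near $t_*$. The points $t_*-\eps e_i$ are interior to $\Omega$ for small $\eps>0$. Hence for $p$ in a neighbourhood $P'$ of $t_*$ in $\partial\Omega$, balls of a fixed radius about the points $p-\eps e_i$ lie in $\Omega$. Consequently, every outer unit normal at a point of $P'$ has all coordinates at least $c$. Fix a compact neighbourhood $P$ of $t_*$ in $\partial\Omega$ inside the relative interior of $P'$, and write $D=N\Omega$. For $p\in NP$, convexity gives
\begin{equation} \label{eq-cap}
\begin{aligned}
& D\cap\{t\ge p-R\}\subset\{|t-p|\le CR\} && \text{for $R>0$},\\
& p-[0,R]^k\subset D && \text{for $R\le cN$}.
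\end{aligned}
\end{equation}
Near $t_*$, the section of $\partial\Omega$ by the plane $t_*+\R e_1+\R e_2$ is a graph with slopes in $[-C,-c]$. Hence if $M\ge2$ and $MR\le cN$, there are $p^1,\dots,p^M\in NP$ with
\begin{equation} \label{eq-chain}
p^{j+1}_1\ge p^j_1+R,\qquad p^{j+1}_2\le p^j_2-R,\qquad p^{j+1}_i=p^j_i\quad(i\ge3).
\end{equation}

We consider measurable functions $S(\cdot,E):X\to\R^d$, indexed by bounded Borel sets $E\subset\fa$, such that
\begin{itemize}
\item[(H1)] $S(z,E)$ is finitely additive in $E$, and $S(T_tz,E)=S(z,E+t)$.
\item[(H2)] There are $C>0$, $\gamma\in(0,1]$ such that for all convex $E\subset[0,1)^k$ and $Y\in\fg$,
\[
\int_X\min\{1,|S(\exp(Y)z,E)-S(z,E)|\}\,d\mu(z)\le C|Y|^\gamma.
\]
\end{itemize}
It follows that for $m\in\Z^k$ and convex $E\subset m+[0,1)^k$,
\begin{equation} \label{eq-site}
\int_X\min\{1,|S(u(y)z,E)-S(z,E)|\}\,d\mu(z)\ll|e^my|^\gamma.
\end{equation}
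Set $S_N=S(\cdot,D)$. For $p\in NP$ and $\ell\in\R$, define the mixed difference
\begin{equation} \label{eq-Theta}
\Theta_{p,\ell}(z)=\sum_{\omega\in\{0,1\}^k}(-1)^{\omega_1+\dots+\omega_k}\,S\big(u(e^\ell\omega)z,\,D-p\big).
\end{equation}
By~\eqref{eq-site}, this depends mainly on the cap $(D-p)\cap\{t\ge-\ell\}$.

\begin{thm} \label{thm-decay}
Assume (H1) and (H2), and let $s_0,\delta,A>0$. There is a constant $C>0$ with the following property. If $N\ge1$, $\ell\in\R$, $|s|\le s_0$ and
\begin{equation} \label{eq-gain}
\Big|\int_Xe^{is\cdot\Theta_{p,\ell}}\,d\mu\Big|\le1-\delta\quad\text{for all $p\in NP$,}
\end{equation}
then
\[
\Big|\int_Xe^{is\cdot S_N}\,d\mu\Big|\le C\Big(\frac{\max\{1,\ell\}}{N}\Big)^A.
\]
\end{thm}

\subsection{Technical lemmas}

For $B\ge1$, say that $\phi:X\to\C$ is \emph{$B$-regular} if $|\phi|\le1$ and $\|\phi\circ\exp(Y)-\phi\|_{L^1}\le B|Y|^\gamma$ for all $Y\in\fg$. In that case $\phi\circ g$ is $B\|g\|$-regular. The constants add under products.

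\begin{lemma} \label{lemma-mix}
For each $r\ge2$ there are $C,\delta_r>0$ such that for all $B$-regular $\phi_1,\dots,\phi_r$ and all $g_1,\dots,g_r\in G$,
\begin{itemize}
\item[(i)] $\big|\int\prod_i\phi_i\circ g_i\,d\mu-\prod_i\int\phi_i\,d\mu\big|\le CB\big(\min_{i\ne j}\|g_ig_j^{-1}\|\big)^{-\delta_r}$,
\item[(ii)] $|\Cum(\phi_1\circ g_1,\dots,\phi_r\circ g_r)|\le CB\big(\max_{i,j}\|g_ig_j^{-1}\|\big)^{-\delta_r}$,
\end{itemize}
where $\Cum$ denotes the joint cumulant.
\end{lemma}

\begin{proof}
(i) Since $G$ has property (T), we can apply the theorem of Bj\"orklund, Einsiedler and Gorodnik~\cite[Theorem~1.1]{BEG20}. This is estimate~(i) for $\phi_i\in C_c^\infty(X)$, with $B$ replaced by a product of Sobolev norms. Those norms involve finitely many derivatives, weighted by a power of a proper height function $\hgt$ on $X$. The cusps satisfy $\mu(\hgt>R)\ll R^{-c}$; see~\cite{KM99}.

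Multiply $\phi_i$ by $1_{\{\hgt\le R\}}$ and convolve on $G$ with a smooth probability density at scale $1/R$. The result is bounded by $1$, has Sobolev norm $O(R^C)$, and is within $O(BR^{-c})$ of $\phi_i$ in $L^1$. Now take $R$ to be a small power of $\min_{i\ne j}\|g_ig_j^{-1}\|$.

(ii) We argue as in~\cite{BG20}. Let $\Delta>1$ be the maximum, let $\delta'\le1$ be an exponent valid in~(i) for all orders up to $r$, and let $\eta=\delta'/3$. For some $1\le l\le r^2$, none of the numbers $\|g_ig_j^{-1}\|$ lies in $(K^\eta,K]$, where $K=\Delta^{\eta^l}$. Then $\|g_ig_j^{-1}\|\le K^\eta$ is an equivalence relation with at least two classes. A product of functions $\phi_i\circ g_i$ from the class of $j$ is an $rBK^\eta$-regular function composed with $g_j$. By~(i), every mixed moment factorises over the classes with error $O(BK^{\eta-\delta'})$. The cumulant is a polynomial in the mixed moments and vanishes when they factorise exactly. This proves~(ii) after decreasing $\delta_r$.
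\end{proof}

The next lemma is the source of the cancellation. In it, $\E$ denotes the average over $\sigma,\tau\in\{0,1\}^M$.

\begin{lemma} \label{lemma-chain}
For $1\le j\le M$, let $F_j$ be a function of $(\sigma_1,\dots,\sigma_j,\tau_j,\dots,\tau_M)$ with $|F_j|=1$. Let $F_j^{ab}$ be its value at $\sigma_j=a$, $\tau_j=b$, and set
$\Phi_j=F_j^{00}\,\overline{F_j^{01}}\,\overline{F_j^{10}}\,F_j^{11}$. Then
\[
\Big|\E\prod_{j=1}^MF_j\Big|^2\le\E\exp\Big\{-\frac1{16}\sum_{j=1}^M(1-\Re\Phi_j)\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\theta_j=\frac1{16}(1-\Re\Phi_j)$, and let $K_j$ be the $2\times2$ matrix $\frac12(F_j^{ab})$. Both depend only on $\sigma_1,\dots,\sigma_{j-1}$ and $\tau_{j+1},\dots,\tau_M$. We have
\[
\|K_j\|^4\le\operatorname{tr}(K_jK_j^*)^2=\tfrac14(3+\Re\Phi_j)\le e^{-4\theta_j}.
\]
Consider the entire function $f(\zeta)=\E\prod_jF_je^{-\zeta\theta_j}$, which is bounded on vertical strips. Define $H_0=1$ and
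\[
H_j(\sigma_1,\dots,\sigma_j,\tau_{j+1},\dots,\tau_M)=\frac12\sum_{\tau_j\in\{0,1\}}F_j\,e^{-\zeta\theta_j}H_{j-1}.
\]
Since $F_j$ and $\theta_j$ do not depend on $\tau_1,\dots,\tau_{j-1}$, we have $f(\zeta)=\E H_M$.

Fix all variables other than $\sigma_j$ and $\tau_j$. Then $H_j$, as a function of $\sigma_j$, is obtained by applying $e^{-\zeta\theta_j}K_j$ to $H_{j-1}$, as a function of $\tau_j$. For $\Re\zeta=-1$ this matrix has norm at most $1$. Hence $\E|H_j|^2\le\E|H_{j-1}|^2$ for all $j$, and $|f(\zeta)|\le1$. For $\Re\zeta=1$, the triangle inequality gives $|f(\zeta)|\le\E e^{-\sum\theta_j}$. The three lines theorem yields $|f(0)|^2\le\E e^{-\sum\theta_j}$.
\end{proof}

For $F:X\to\C$ with $|F|=1$, define
\[
\partial_yF=(F\circ u(y))\,\overline F,\qquad
\square_\xi F=\partial_{e^{-\xi_1}e_1}\cdots\partial_{e^{-\xi_k}e_k}F,\qquad y,\xi\in\R^k.
\]
These operations commute with each other and respect products.

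\begin{lemma} \label{lemma-vdc}
If $|F|=1$, then for all $y\in\R^k$ and integers $J\ge2$,
\[
\Big|\int F\,d\mu\Big|^2\le\frac1J+\Big(1-\frac1J\Big)\max_{1\le j<J}\Big|\int\partial_{jy}F\,d\mu\Big|.
\]
\end{lemma}

\begin{proof}
This is van der Corput's inequality. By invariance of $\mu$ and Cauchy--Schwarz, the left-hand side is at most $\int|J^{-1}\sum_{j=1}^JF\circ u(jy)|^2\,d\mu$. Expand the square.
\end{proof}

\subsection{Proof of the decay estimate}

\begin{proof}[Proof of Theorem~\ref{thm-decay}]
Let $\ell'=\max\{1,\ell\}$, and set
\[
M=\lfloor c_0(N/\ell')^{1/3}\rfloor,\qquad L=M\ell',\qquad R=ML.
\]
Here $c_0$ is small enough that there are points $p^1,\dots,p^M$ as in~\eqref{eq-chain}. Write $Z=e^{is\cdot S_N}$. We must show that $\int Z\,d\mu$ decays faster than any power of $1/M$, and we may assume that $M$ exceeds any given constant. Call a quantity \emph{negligible} if it is $O(N^Ce^{-cL})$. Since $L\ge M$ and $L\gg N^{1/3}$, such a quantity is $O(e^{-cM})$. Write $F\simeq F'$ if $\|F-F'\|_{L^1}$ is negligible.

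A \emph{site} is a point $m\in\Z^k$ for which $D_m=D\cap(m+[0,1)^k)$ is nonempty. There are $O(N^k)$ sites, and $Z=\prod_mZ_m$ where $Z_m=e^{is\cdot S(\cdot,D_m)}$. By (H1) and (H2), $Z_m\circ T_{-m}$ is $C$-regular. By~\eqref{eq-site},
\begin{equation} \label{eq-small}
\|\partial_yZ_m-1\|_{L^1}\ll|e^my|^\gamma.
\end{equation}
This bound persists if a bounded number of further operations $\partial_{y'}$ are applied, since each one at most doubles the left-hand side.

\vspace{1ex}\noindent{\bf Step 1: reduction to two directions.}
For $i=3,\dots,k$ in turn, apply Lemma~\ref{lemma-vdc} with $y=e^{L-p^1_i}e_i$ and $J=\lfloor e^L\rfloor$. We obtain numbers $\xi_i\in[p^1_i-2L,\,p^1_i-L]$ such that
\begin{equation} \label{eq-step1}
\Big|\int Z\,d\mu\Big|^{2^{k-2}}\le\Big|\int\prod_m\tilde Z_m\,d\mu\Big|+O(e^{-L}),
\qquad
\tilde Z_m=\partial_{e^{-\xi_3}e_3}\cdots\partial_{e^{-\xi_k}e_k}Z_m.
\end{equation}
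(For $k=2$, take $\tilde Z_m=Z_m$.) Let $I$ be the set of sites with $m_i\ge p^1_i-3L$ for all $i\ge3$. By~\eqref{eq-small}, $\prod_m\tilde Z_m\simeq\prod_{m\in I}\tilde Z_m$.

\vspace{1ex}\noindent{\bf Step 2: triangular structure.}
Partition $I$ into the slabs
\[
I_j=\{m\in I:\ p^j_1-R/2\le m_1<p^{j+1}_1-R/2\},\qquad 1\le j\le M,
\]
omitting the lower bound for $j=1$ and the upper bound for $j=M$. Let $B_j$ be the set of sites with $m\ge p^j-3L$. By~\eqref{eq-cap}, $|m-p^j|\ll L$ on $B_j$. Since $R=ML$ and $M$ is large, $B_j\subset I_j$.

Let $m\in I_j$. We claim that
\begin{equation} \label{eq-tri}
m_1\le p^l_1-3L\quad\text{for $l>j$},\qquad m_2\le p^l_2-3L\quad\text{for $l<j$}.
\end{equation}
The first inequality follows from the definition of $I_j$. If the second fails for some $l<j$, then $m\in B_l$, because $m\in I$ and $m_1\ge p^l_1$. This is impossible since $B_l\subset I_l$.

Set $y_j=e^{L-p^j_1}e_1$ and $y_j'=e^{L-p^j_2}e_2$. For $\sigma,\tau\in\{0,1\}^M$, the point
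\[
z_*=u\Big(\sum_l\sigma_ly_l+\sum_l\tau_ly_l'\Big)z
\]
has law $\mu$ when $z$ does. Define
\[
F_j(z;\sigma,\tau)=\prod_{m\in I_j}\tilde Z_m\Big(u\Big(\sum_{l\le j}\sigma_ly_l+\sum_{l\ge j}\tau_ly_l'\Big)z\Big).
\]
By~\eqref{eq-tri}, the sum $y$ of the perturbations omitted here satisfies $|e^my|\le Me^{-2L}$ for $m\in I_j$. Hence~\eqref{eq-small} gives $\prod_{m\in I}\tilde Z_m(z_*)\simeq\prod_jF_j$, uniformly in $\sigma,\tau$. Average over $\sigma,\tau$, apply Lemma~\ref{lemma-chain} for each $z$, and use Cauchy--Schwarz in $z$. Up to a negligible error,
\begin{equation} \label{eq-step2}
\Big|\int\prod_m\tilde Z_m\,d\mu\Big|^2\le\E\int\exp\Big\{-\frac1{16}\sum_{j=1}^M(1-\Re\Phi_j)\Big\}\,d\mu.
\end{equation}

Next we identify $\Phi_j$. Let $\xi^j=(p^j_1-L,\,p^j_2-L,\,\xi_3,\dots,\xi_k)$, so that $p^j-2L\le\xi^j\le p^j-L$. Then $\Phi_j$ is the value of $\prod_{m\in I_j}\square_{\xi^j}Z_m$ at the point $u(-\bar y_j)z_*$, where
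\[
\bar y_j=\sum_{l\ge j}\sigma_ly_l+\sum_{l\le j}\tau_ly_l'.
\]
By~\eqref{eq-small}, the sites outside $B_j$ can be discarded, so
\[
\Phi_j\simeq W_j(u(-\bar y_j)z_*)\quad\text{where}\quad W_j=\prod_{m\in B_j}\square_{\xi^j}Z_m.
\]
By~\eqref{eq-norm}, $W_j\circ T_{-p^j}$ is $e^{CL}$-regular. Also $|e^{p^j}\bar y_j|\ll e^L$ by~\eqref{eq-chain}. Hence for each fixed $\sigma,\tau$,
\begin{equation} \label{eq-Phi}
\Phi_j\simeq\phi_j(T_{p^j}z_*),\qquad\text{$\phi_j$ is $e^{CL}$-regular},\qquad\int\phi_j\,d\mu=\int W_j\,d\mu.
\end{equation}

\vspace{1ex}\noindent{\bf Step 3: gain in a single factor.}
We claim that there is $\delta'>0$, depending only on $\delta$ and $k$, such that
\begin{equation} \label{eq-step3}
\Big|\int W_j\,d\mu\Big|\le1-\delta'\quad\text{for all $j$.}
\end{equation}
Write $p=p^j$ and $\xi=\xi^j$. By $k$ applications of Lemma~\ref{lemma-vdc} with $J=2$, it suffices to show that $|\int\square_{p-\ell}W_j\,d\mu|\le1-\delta/2$.

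Let $\eta\in(0,1)$ be a small constant, and let $H$ be the product of $\square_{p-\ell}Z_m$ over the sites $m\ge p-\eta L$. For $M$ large, $\ell'\le\eta L/2$. Hence by~\eqref{eq-small},
\[
\square_{p-\ell}W_j\simeq\square_\xi H,\qquad H\simeq\square_{p-\ell}Z.
\]
Now $\square_{p-\ell}Z=e^{\pm is\cdot\Theta_{p,\ell}}\circ T_p$, so $|\int H\,d\mu|\le1-\frac34\delta$ by~\eqref{eq-gain}. By~\eqref{eq-norm} and~\eqref{eq-cap}, the function $\tilde H=H\circ T_{-p}$ is $e^{C\eta L}$-regular, with $C$ independent of $\eta$.

The function $\square_\xi H$ is the product over $\omega\in\{0,1\}^k$ of $\tilde H$ or its conjugate, composed with $g_\omega=u(e^{p-\xi}\omega)T_p$. Since $p-\xi\ge L$, we have $\|g_\omega g_{\omega'}^{-1}\|\gg e^{L/2}$ for $\omega\ne\omega'$. By Lemma~\ref{lemma-mix}(i),
\[
\int\square_\xi H\,d\mu=\Big|\int H\,d\mu\Big|^{2^k}+O\big(\exp\{C\eta L-\tfrac12\delta_{2^k}L\}\big).
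\]
Fix $\eta$ so small that the error is negligible. This proves~\eqref{eq-step3}.

\vspace{1ex}\noindent{\bf Step 4: conclusion.}
Fix $\sigma,\tau$ and an integer $r\ge1$. Let $Y_j=\Re\big(\phi_j\circ T_{p^j}-\int\phi_j\,d\mu\big)$. In the expansion of $\int(\sum_jY_j)^{2r}d\mu$, there are $O(M^r)$ terms in which no index occurs exactly once. For each remaining term, group equal indices and apply Lemma~\ref{lemma-mix}(i). Since $\|T_{p^i-p^j}\|\ge e^R$ for $i\ne j$, the term is $O(e^{CL-cR})$, where $c$ depends on $r$. This is $O(e^{-M})$ for $M$ large, because $R=ML$. Hence $\int(\sum_jY_j)^{2r}d\mu\ll M^r$.

By Markov's inequality, \eqref{eq-Phi} and~\eqref{eq-step3}, we have $\sum_j(1-\Re\Phi_j)\ge\delta'M/2$ outside a set of measure $O(M^{-r})$, uniformly in $\sigma,\tau$. So the right-hand side of~\eqref{eq-step2} is $O(M^{-r})$. Since $r$ is arbitrary, the result follows from~\eqref{eq-step1}.
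\end{proof}

\section{Local limit theorems and local large deviations}
\label{sec-llt}

Subsection~\ref{sec-absset} states an abstract result, which is proved in Subsections~\ref{sec-tech} and~\ref{sec-pfabs}. Its hypotheses are checked for H\"older observables in Subsection~\ref{sec-holder} and for lattice sums in Subsection~\ref{sec-lattice}.

\subsection{Abstract set up}
\label{sec-absset}

We continue to assume (H1) and (H2). Let $a_R>0$, $R\ge1$, be continuous, strictly increasing and regularly varying with positive index. Let $\beta_R\in\R^d$, and let $\psi:\R^d\to\C$ be continuous with $\Re\psi(s)\ge c|s|^\alpha$ for some $\alpha>0$. We require a global limit law, with independence for well separated copies.
\begin{itemize}
\item[(H3)] Let $K,J\ge1$ be fixed, and let $R\to\infty$ along a sequence. Let $E_R\subset[-KR,KR]^k$ be convex with $R^{-k}|E_R|\to\vartheta\ge0$. Let $g_1,\dots,g_J\in G$ depend on $R$ and satisfy
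\[
\|T_tg_ig_j^{-1}T_{-t'}\|\ge\exp(R^{1/4})\quad\text{for all $t,t'\in E_R$, $i\ne j$.}
\]
Then the vectors $a_R^{-1}\big(S(g_jz,E_R)-\beta_R|E_R|\big)$, $1\le j\le J$, converge jointly in distribution to independent vectors with characteristic function $e^{-\vartheta\psi}$.
\end{itemize}
Set $b_N=\beta_N|N\Omega|$, and let $\rho$ be the density with characteristic function $e^{-|\Omega|\psi}$. Call a compact set $\cK\subset\R^d$ \emph{nonresonant} if there are $\ell\in\R$, $\delta>0$ such that~\eqref{eq-gain} holds for all $s\in\cK$ and all large $N$.

\begin{thm} \label{thm-abs}
Assume (H1)--(H3).
\begin{itemize}
\item[(a)] For all $h,A>0$ there is $C>0$ such that for all $N,K\ge1$, $x\in\R^d$,
\[
\mu\big(S_N-b_N\in\Pi_h(x)\big)\le\frac C{a_N^d}\Big\{K^d\mu\big(S_N-b_N\in\Pi_{h+a_N}(x)\big)+K^{-A}\Big\}.
\]
\item[(b)] If all compact subsets of $\R^d\setminus\{0\}$ are nonresonant, then~\eqref{eq-llt} holds.
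\item[(c)] If $S_N$ is $\Z^d$-valued and all compact subsets of $[-\pi,\pi]^d\setminus\{0\}$ are nonresonant, then~\eqref{eq-lltZ} holds.
\end{itemize}
\end{thm}

\subsection{Technical lemmas}
\label{sec-tech}

\begin{lemma} \label{lemma-smalls}
Assume (H1)--(H3). There are $\ell_1,\delta,c>0$ such that~\eqref{eq-gain} holds whenever $\ell_1\le\ell\le cN$ and $|s|=1/a_\ell$.
\end{lemma}

\begin{proof}
Take $c$ from~\eqref{eq-cap}, and consider any sequence of such $(\ell,N,s)$, with points $p\in NP$, along which $\ell\to\infty$. We split $D-p$ into three parts and estimate their contributions to $\Theta_{p,\ell}$.

The first part is where $\min_it_i<-\lceil\ell+\sqrt\ell\,\rceil$. On each unit cube, take the difference in the smallest coordinate first. By~\eqref{eq-cap} and~\eqref{eq-site}, the contribution $\Theta'$ of this part satisfies
\[
\int\min\{1,|\Theta'|\}\,d\mu\ll\sum_{j>\ell+\sqrt\ell}j^ke^{\gamma(\ell-j)}\to0.
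\]

The second part is where $-\lceil\ell+\sqrt\ell\,\rceil\le\min_it_i<-\ell+\sqrt\ell$. It is a disjoint union of $k$ convex sets of volume $o(\ell^k)$ within distance $O(\ell)$ of $0$. The centring constants cancel in~\eqref{eq-Theta}. So by (H3) with $J=1$ and $\vartheta=0$, its contribution is $o(a_\ell)$ in probability.

The third part is the convex set $E=(D-p)\cap\{t\ge-\ell+\sqrt\ell\}$. By~\eqref{eq-cap}, it lies within distance $O(\ell)$ of $0$. After passing to a subsequence, $\ell^{-k}|E|\to\vartheta\ge\vartheta_0$, where $\vartheta_0=|[0,1]^k|$, and $a_\ell s$ converges to a unit vector $s'$. For $t,t'\in E$ and $\omega\ne\omega'$, estimate~\eqref{eq-norm} gives
\[
\|T_tu(e^\ell(\omega-\omega'))T_{-t'}\|=\|T_{t-t'}u(e^{\ell+t'}(\omega-\omega'))\|\gg e^{\sqrt\ell/2}.
\]
Hence (H3) applies with $J=2^k$, and $|\int e^{is\cdot\Theta_{p,\ell}}d\mu|\to\exp\{-2^k\vartheta\Re\psi(s')\}$. This limit is bounded away from $1$ independently of the sequence.
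\end{proof}

Let $\Psi_N(s)=\int e^{is\cdot(S_N-b_N)}\,d\mu$.

\begin{cor} \label{cor-Psi}
Assume (H1)--(H3). There is $\eps>0$ such that for every $A>0$,
\[
|\Psi_N(s)|\ll(1+a_N|s|)^{-A}\quad\text{for all $N\ge1$, $|s|\le\eps$.}
\]
The same estimate holds on every nonresonant compact set.
\end{cor}

\begin{proof}
Let $\eps=1/a_{\ell_1}$. For $0<|s|\le\eps$, define $\ell\ge\ell_1$ by $|s|=1/a_\ell$. If $\ell>cN$, then $a_N|s|\ll1$ and there is nothing to prove. Otherwise, $a_N|s|=a_N/a_\ell\ll(N/\ell)^C$ by Potter's bounds, and we apply Lemma~\ref{lemma-smalls} and Theorem~\ref{thm-decay}. On a nonresonant compact set, Theorem~\ref{thm-decay} gives decay faster than any power of $1/N$, while $a_N\ll N^C$.
\end{proof}

To verify (H3), we approximate by sums $W=\sum_m\phi_m\circ T_m$, where $m\in\Z^k$ runs over the unit cubes meeting $E_R$.

\begin{lemma} \label{lemma-indep}
Suppose that the components of $R^{-C}\phi_m$ are $R^C$-regular, and that all cumulants of $W$ converge to those of a law with exponential moments. Then for $g_1,\dots,g_J$ as in (H3), the vectors $W\circ g_j$ converge jointly in distribution to independent vectors with that law.
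\end{lemma}

\begin{proof}
A joint cumulant involving two different indices $j$ is a sum of $R^{O(1)}$ terms. By Lemma~\ref{lemma-mix}(ii), each is at most $R^{O(1)}\exp(-cR^{1/4})$. Now use the method of moments.
\end{proof}

\begin{lemma} \label{lemma-gauss}
Assume (H1) and (H2), and that $\int S(\cdot,E)\,d\mu=\beta|E|$. Suppose that the functions $S(\cdot,E)$, for convex $E\subset[0,1)^k$, are bounded in $L^{5/2}$. Suppose also that $R^{-k}\Cov S(\cdot,E_R)\to\vartheta\Sigma$ for all $E_R$ as in (H3). Then the conclusion of (H3) holds with $a_R=R^{k/2}$, $\beta_R=\beta$ and $\psi(s)=\frac12s\cdot\Sigma s$.
\end{lemma}

\begin{proof}
Write $S(\cdot,E_R)=\sum_mf_m\circ T_m$, where $f_m=S(\cdot,(E_R-m)\cap[0,1)^k)$. Let $[f]_K$ be $f$ with each component clamped to $[-K,K]$. By (H2), the components of $K^{-1}[f_m]_K$ are $C$-regular for $K\ge1$.

Set $f_m'=f_m-[f_m]_{R^{1/10}}$. These functions are bounded in $L^{5/2}$, satisfy the estimate in (H2) uniformly, and tend to $0$ in $L^2$ uniformly in $m$. Clamping them at a small power of $e^{|m-m'|}$ and applying Lemma~\ref{lemma-mix}(i) gives
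\[
|\Cov(f_m'\circ T_m,\,f_{m'}'\circ T_{m'})|\ll e^{-c|m-m'|}.
\]
These covariances also tend to $0$ uniformly, so $\sum_mf_m'\circ T_m$ has variance $o(R^k)$.

It remains to consider the centred version $W$ of $R^{-k/2}\sum_m[f_m]_{R^{1/10}}\circ T_m$. Its covariance converges to $\vartheta\Sigma$. By Lemma~\ref{lemma-mix}(ii), its cumulants of order $r\ge3$ are $O(R^{k+r/10-kr/2})=o(1)$. Apply Lemma~\ref{lemma-indep}.
\end{proof}

\subsection{Proof of the abstract LLT and LLD}
\label{sec-pfabs}

\begin{proof}[Proof of Theorem~\ref{thm-abs}]
Let $\phi:\R^d\to\C$ be continuous and integrable, and suppose that $\hat\phi(s)=\int\phi(y)e^{-is\cdot y}dy$ has compact support. Then
\begin{equation} \label{eq-inv}
\int\phi(S_N-b_N-x)\,d\mu=\frac1{(2\pi)^d}\int_{\R^d}\hat\phi(s)e^{-is\cdot x}\Psi_N(s)\,ds.
\end{equation}

(a) The estimate is trivial for $K\ge a_N$, so let $K<a_N$. As in~\cite{Stone65,MT22}, choose $\phi\ge1_{\Pi_h(0)}$ with $\hat\phi$ smooth and supported in $\{|s|\le\eps\}$. Let $\chi$ be smooth and compactly supported with $\chi=1$ on the unit ball. Write $\phi=\phi_1+\phi_2$, where $\hat\phi_1(s)=\hat\phi(s)\chi(a_Ns/K)$.

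Since $\hat\phi_2$ vanishes for $a_N|s|\le K$, Corollary~\ref{cor-Psi} shows that $\phi_2$ contributes $O(a_N^{-d}K^{-A})$ to~\eqref{eq-inv}. Integration by parts gives
\[
|\phi_1(y)|\ll(K/a_N)^d(1+K|y|/a_N)^{-A-d}.
\]
This is $O(K^da_N^{-d})$ on $\Pi_{h+a_N}(0)$ and $O(K^{-A}a_N^{-d})$ elsewhere, which proves~(a).

(b) By (H3), $\Psi_N(s/a_N)\to e^{-|\Omega|\psi(s)}$ for all $s$. The bound in Corollary~\ref{cor-Psi} holds on the support of $\hat\phi$. Rescaling~\eqref{eq-inv} and using dominated convergence, we obtain
\[
a_N^d\int\phi(S_N-b_N-x)\,d\mu-\rho(x/a_N)\int\phi(y)\,dy\to0\quad\text{uniformly in $x$.}
\]
There are functions $\phi^-\le1_{\Pi_h(0)}\le\phi^+$ of this kind with $\int(\phi^+-\phi^-)$ arbitrarily small. Hence~\eqref{eq-llt} holds.

(c) Apply the same argument to the inversion formula on $[-\pi,\pi]^d$.
\end{proof}

\subsection{H\"older observables}
\label{sec-holder}

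Let $v$ be as in Theorem~\ref{thm-holder}, and set $S(z,E)=\int_Ev(T_tz)\,dt$.

\begin{prop} \label{prop-holder}
Conditions (H1)--(H3) hold with $a_R=R^{k/2}$, $\beta_R=0$ and $\psi(s)=\frac12s\cdot\Sigma s$. Every compact set $\cK\subset\R^d\setminus\{0\}$ is nonresonant.
\end{prop}

\begin{proof}
Conditions (H1) and (H2) are immediate. By Lemma~\ref{lemma-mix}(i), the matrices $C(t)=\int v\,(v\circ T_t)^{\mathsf T}d\mu$ decay exponentially. By convexity, $R^{-k}|E_R\cap(E_R-t)|\to\vartheta$ for each $t$. Hence
\[
R^{-k}\Cov S(\cdot,E_R)=R^{-k}\int_\fa C(t)\,|E_R\cap(E_R-t)|\,dt\to\vartheta\Sigma,
\]
and (H3) follows from Lemma~\ref{lemma-gauss}.

Fix $\ell=\ell_1$ as in Lemma~\ref{lemma-smalls}. We have
\[
\Theta_{p,\ell}(z)=\int_{D-p}\sum_\omega(-1)^{\omega_1+\dots+\omega_k}\,v\big(u(e^{\ell+t}\omega)T_tz\big)\,dt,
\]
and the integrand is $O(e^{\gamma\min_it_i})$ uniformly in $z$. By~\eqref{eq-cap}, these integrals have uniformly small tails. So the functions $\Theta_{p,\ell}$ are uniformly bounded and equicontinuous.

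Suppose that $\cK$ is not nonresonant. By the Arzel\`a--Ascoli theorem, some sequence of these functions with $N\to\infty$ converges pointwise to a continuous function $\Theta$ with $|\int e^{is\cdot\Theta}d\mu|=1$ for some $s\in\cK$. Since $X$ is connected and $\mu$ has full support, $s\cdot\Theta$ is constant. This contradicts Lemma~\ref{lemma-smalls} at the frequency $s/(a_\ell|s|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-holder}]
The LLT follows from Proposition~\ref{prop-holder} and Theorem~\ref{thm-abs}(b). By Lemma~\ref{lemma-mix}(ii), each cumulant of $S_N$ is $O(N^k)$, so each moment of $N^{-k/2}S_N$ is bounded. The LLD follows from Markov's inequality and Theorem~\ref{thm-abs}(a) with $K=1+N^{-k/2}|x|$.
\end{proof}

\subsection{Lattice sums}
\label{sec-lattice}

Now let $X=\SL_n(\R)/\SL_n(\Z)$, $n\ge3$, and let $V$ be as in Theorem~\ref{thm-lattice}. Set
\[
f_E(w)=V(w)1_E(t(w)),\qquad S(z,E)=\sum_wf_E(w),
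\]
summing as before over primitive pairs $\pm w$ in $z$. In each orthant, Lebesgue measure is $dq\,dt^1\cdots dt^{n-1}$. Hence $dw=d\lambda\,dt$ is a $G$-invariant measure on $\R^n/\pm$. For measurable $f\ge0$, the mean value formulas of Siegel~\cite{Siegel45} and Rogers~\cite{Rogers55} for primitive vectors read
\begin{equation} \label{eq-Rogers}
\int_X\sum_wf(w)\,d\mu=\int f\,dw,\qquad
\int_X\sum_{w\ne w'}f(w,w')\,d\mu=\iint f\,dw\,dw'.
\end{equation}
The second sum is over distinct pairs $\pm w$, $\pm w'$, and this is the formula that requires $n\ge3$. In particular, if $V\in L^2(\lambda)$, then
\begin{equation} \label{eq-var}
\int S(\cdot,E)\,d\mu=|E|\int V\,d\lambda,\qquad\Cov S(\cdot,E)=|E|\int VV^{\mathsf T}d\lambda.
\end{equation}

\begin{prop} \label{prop-lattice}
Conditions (H1)--(H3) hold with $a_N$, $b_N$ and $\psi$ as in Section~\ref{sec-intro}.
\end{prop}

\begin{proof}
Condition (H1) holds because $t(T_rw)=t(w)-r$, while $q$ and $\varsigma$ are invariant under the flow.

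Let $g=\exp Y$ with $Y$ small. If $t(w)$ lies in a bounded set, then the coordinates of $w$ have comparable moduli. Hence $\varsigma(gw)=\varsigma(w)$, $t(gw)=t(w)+O(|Y|)$ and $q(gw)=rq(w)$, where $r=1+O(|Y|)$ depends on $w$ only through $t(w)$ and $\varsigma(w)$. For convex $E\subset[0,1)^k$, the $O(|Y|)$-neighbourhood of $\partial E$ has volume $O(|Y|)$. So by~\eqref{eq-V},
\begin{equation} \label{eq-H2w}
\int\min\{1,|f_E(gw)-f_E(w)|\}\,dw\ll|Y|^\gamma.
\end{equation}
This estimate is trivial when $Y$ is not small. Condition (H2) follows by~\eqref{eq-Rogers}. The same argument applies to any Lipschitz function of $V$ that vanishes at $0$. It remains to verify (H3).

\vspace{1ex}\noindent{\bf The Gaussian case.}
The number of lattice points in a fixed ball belongs to $L^r(\mu)$ for all $r<n$; see~\cite[Lemmas~3.1 and~3.10]{EMM98}. So for bounded $V$, Lemma~\ref{lemma-gauss} applies by~\eqref{eq-var}. For general $V\in L^2(\lambda)$, apply this to $[V]_K$ and let $K\to\infty$, controlling the remainder by~\eqref{eq-var}.

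\vspace{1ex}\noindent{\bf The stable case.}
Here $\beta_R=\int V1_{\{|V|\le a_R\}}d\lambda$, and the measures $R^k\lambda(V/a_R\in\cdot)$ converge vaguely to $\Lambda$ on $\R^d\setminus\{0\}$. Let $\eta\in(0,1)$. Choose a Lipschitz function $\chi:\R^d\to[0,1]$ equal to $1$ for $\eta\le|x|\le1/\eta$ and supported in $\eta/2\le|x|\le2/\eta$. Set $V_R=(V/a_R)\chi(V/a_R)$.

Consider the lattice sum over $E_R$ with weight $V/a_R-V_R$. By~\eqref{eq-var} and Karamata's theorem, the part with $|V|\le a_R$ has variance $O(\eta^{2-\alpha})$ as $R\to\infty$. The part with $|V|>a_R$ vanishes outside a set of measure $O(\eta^\alpha)$. Since $\eta$ is arbitrary, it suffices to prove the following. The $J$ sums with weight $V_R$ converge to independent compound Poisson vectors, whose jump measure is the image of $\vartheta\Lambda$ under $x\mapsto x\chi(x)$.

Write the sum with weight $V_R$ as $\sum_mf_m\circ T_m$, as in Lemma~\ref{lemma-gauss}, and set $\phi_m=[f_m]_{2/\eta}$. A constant multiple of each component of $\phi_m$ is $C$-regular. Call a point $w$ \emph{marked} if $V_R(w)\ne0$. Then $\lambda(V_R\ne0)\ll R^{-k}$. By~\eqref{eq-Rogers}, the mean number of marked points with $t(w)$ in a given unit cube is $O(R^{-k})$. The mean number of pairs of distinct marked points in two given unit cubes, equal or not, is $O(R^{-2k})$. In particular, $W=\sum_m\phi_m\circ T_m$ equals $\sum_mf_m\circ T_m$ outside a set of measure $O(R^{-k})$.

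Expand the $r$th cumulant of $s\cdot W$ as a sum over $(m_1,\dots,m_r)$. There are three kinds of terms.
\begin{itemize}
\item Tuples of diameter at least $(\log R)^2$ contribute $o(1)$ in total, by Lemma~\ref{lemma-mix}(ii).
\item There are $R^k(\log R)^{O(1)}$ other nonconstant tuples. Each contributes $O(R^{-2k})$, since this bounds the full mixed moment and also every product of two or more moments.
\item The constant tuples contribute $|E_R|\int(s\cdot V_R)^rd\lambda+O(R^{-k})$.
\end{itemize}
So the cumulant converges to $\vartheta\int(s\cdot x\,\chi(x))^r\,d\Lambda(x)$. These are the cumulants of the required compound Poisson law, and Lemma~\ref{lemma-indep} completes the proof.
\end{proof}

\begin{prop} \label{prop-nonres}
Let $\cK\subset\R^d$ be compact with $\lambda(s\cdot V\notin2\pi\Z)>0$ for all $s\in\cK$. Then $\cK$ is nonresonant.
\end{prop}

\begin{proof}
By Fatou's lemma and compactness, there is $\eta\in(0,1)$ such that
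\begin{equation} \label{eq-eta}
\lambda\big(\dist(s\cdot V,2\pi\Z)>4\eta\big)>\eta\quad\text{for all $s\in\cK$.}
\end{equation}
Let $\eta'=\eta/(1+\max_\cK|s|)$. We take $\ell$ negative, with $\eps=e^\ell$ small. For $p\in NP$,
\[
\Theta_{p,\ell}=\sum_wF(w),\qquad F(w)=\sum_\omega(-1)^{\omega_1+\dots+\omega_k}f_{D-p}(u(\eps\omega)w).
\]
Summing~\eqref{eq-H2w} over unit cubes and using~\eqref{eq-cap}, we obtain
\[
\int\min\{1,|F|\}\,dw\ll\sum_{j\ge0}(1+j)^k(\eps e^{-j})^\gamma\ll\eps^\gamma.
\]
Choose $\eps$ so small that this integral is at most $\eta'/2$.

Next we find points $w$ at which only one term of $F$ survives. Each $U_i$ is a multiple of an elementary matrix, with its entry in row $r_i$ and column $c_i$ say. Since the $U_i$ commute, no $r_i$ equals any $c_j$. Let $\pi_i\in\fa$ be the traceless part of the diagonal matrix with a single entry $1$ in position $r_i$. Then $\chi_j(\pi_i)\in\{0,1\}$ and $\chi_i(\pi_i)=1$, so $\pi_i\ge e_i$. For $|t(w)|\le1$ and $y$ small,
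\[
t(u(y)w)=t(w)+\sum_i\kappa_i(w)\,y_i\,\pi_i+O(|y|^2),
\]
where $\kappa_i(w)$ is a nonzero constant times $w_{c_i}/w_{r_i}$. Thus $|\kappa_i(w)|\ge c$, and the sign of $\kappa_i(w)$ depends only on $\varsigma=\varsigma(w)$. Define $\omega^\varsigma_i=0$ if this sign is positive and $\omega^\varsigma_i=1$ otherwise. For $y=\eps(\omega-\omega^\varsigma)$, all the numbers $\kappa_i(w)y_i$ are nonnegative. Hence for $\omega\ne\omega^\varsigma$ and $\eps$ small,
\begin{equation} \label{eq-out}
\nu\cdot\big(t(u(y)w)-t(w)\big)\ge c\eps
\end{equation}
for every outer unit normal $\nu$ at a point of $P'$.

Let $E$ be the set of $t\in D-p$ with $|t|\le1$ that are within distance $c\eps/2$ of $\partial(D-p)$. For $N$ large, $D-p$ contains $-[0,1]^k$ and is disjoint from $(0,1]^k$. Integrating along lines parallel to $(1,\dots,1)$ shows that $|E|\gg\eps$. Also for $N$ large, the boundary points within distance $2$ of $0$ lie in $NP'-p$. So by~\eqref{eq-out}, if $t(w)\in E$ and $\omega\ne\omega^\varsigma$, then $t(u(y)w)\notin D-p$. This means that
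\[
F(u(-\eps\omega^\varsigma)w)=\pm V(w)\quad\text{whenever $t(w)\in E$.}
\]
By~\eqref{eq-eta} and invariance of $dw$, the set $B=\{\dist(s\cdot F,2\pi\Z)>4\eta\}$ has measure $|B|\gg\eta\eps$ for all $s\in\cK$.

By~\eqref{eq-Rogers} and Markov's inequality, $\sum_w|F(w)|<\eta'$ with probability at least $\frac12$. In that case $|s\cdot\Theta_{p,\ell}|\le\eta$. On the other hand, the number of points $w\in B$ of the lattice with $\sum_{w'\ne w}|F(w')|<\eta'$ is at least
\[
\sum_{w\in B}\Big(1-\frac1{\eta'}\sum_{w'\ne w}\min\{1,|F(w')|\}\Big).
\]
By~\eqref{eq-Rogers}, this has mean at least $|B|/2$. There is at most one such point, because $|F|>\eta'$ on $B$. When there is one, $\dist(s\cdot\Theta_{p,\ell},2\pi\Z)\ge3\eta$. So $e^{is\cdot\Theta_{p,\ell}}$ lies in each of two separated arcs with probability bounded below, uniformly in $s\in\cK$, $p\in NP$ and large $N$. This gives~\eqref{eq-gain}.
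\end{proof}

Theorem~\ref{thm-lattice} is immediate from Propositions~\ref{prop-lattice} and~\ref{prop-nonres} and Theorem~\ref{thm-abs}(b),(c).

\begin{proof}[Proof of Corollary~\ref{cor-count}]
Since $|w_i|=q^{1/n}e^{-t^i}$, we have $\mathcal N_T=S_N$ with $N=\log T$, $V=1_{\{q\le c\}}$ and $\Omega=\{\min_it^i\ge-1\}$. Here $|\Omega|=n^{n-1}/(n-1)!$ and $\int V\,d\lambda=\Sigma=2^{n-1}c/\zeta(n)$. Apply Theorem~\ref{thm-lattice}(b). The Poisson law with mean $m_T$ satisfies the same LLT, and the last statement follows by Scheff\'e's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lld}]
Let $Q=1+|x|/a_N$ and $\mathcal T=N^k\lambda(|V|>|x|)$. For bounded $Q$, we have $\mathcal T\gg1$ and the result follows from Theorem~\ref{thm-abs}(a) with $K=1$. So let $Q$ be large. By Potter's bounds, $\mathcal T=Q^{-\alpha+o(1)}$, where $o(1)$ refers to $Q\to\infty$ uniformly in $N$.

Call a summand of $S_N$ \emph{big} if $|V(w)|>a_NQ^{3/4}$. By~\eqref{eq-Rogers}, the probability of two or more big summands is at most $Q^{-3\alpha/2+o(1)}$. Let $S'$ be the sum of the summands that are not big, minus $b_N$. By~\eqref{eq-var} and Karamata's theorem, $S'$ has mean $O(a_NQ^{3/4})$ and variance at most $a_N^2Q^{3(2-\alpha)/4+o(1)}$. With $\eta=(2-\alpha)/16$, Chebyshev's inequality gives
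\[
\mu(|S'|>a_NQ^{1-\eta})\le Q^{-\alpha-2\eta+o(1)}.
\]
Outside these two events, $S_N-b_N\in\Pi_{h+a_N}(x)$ forces a summand with $|V(w)-x|\le C|x|Q^{-\eta}$. Hence
\[
\mu\big(S_N-b_N\in\Pi_{h+a_N}(x)\big)\ll N^k\lambda\big(|V-x|\le C|x|Q^{-\eta}\big)+Q^{-c}\mathcal T.
\]
The right-hand side is $O(\mathcal T)$ in general, and $O(Q^{-c}\mathcal T)$ under~\eqref{eq-local}. Apply Theorem~\ref{thm-abs}(a) with $A$ large, taking $K=Q^{\kappa/d}$ in general and $K=Q^{c/d}$ under~\eqref{eq-local}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD01}
J.~Aaronson and M.~Denker. Local limit theorems for partial sums of stationary sequences generated by Gibbs-Markov maps. \emph{Stoch. Dyn.} \textbf{1} (2001) 193--237.

\bibitem{BNS92}
L.~Babai, N.~Nisan and M.~Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \emph{J. Comput. System Sci.} \textbf{45} (1992) 204--232.

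\bibitem{Berger19}
Q.~Berger. Notes on random walks in the Cauchy domain of attraction. \emph{Probab. Theory Related Fields} \textbf{175} (2019) 1--44.

\bibitem{BEG20}
M.~Bj\"orklund, M.~Einsiedler and A.~Gorodnik. Quantitative multiple mixing. \emph{J. Eur. Math. Soc.} \textbf{22} (2020) 1475--1529.

\bibitem{BG20}
M.~Bj\"orklund and A.~Gorodnik. Central limit theorems for group actions which are exponentially mixing of all orders. \emph{J. Anal. Math.} \textbf{141} (2020) 457--482.

\bibitem{BG23a}
M.~Bj\"orklund and A.~Gorodnik. Central limit theorems for generic lattice point counting. \emph{Selecta Math. (N.S.)} \textbf{29} (2023).

\bibitem{BG23b}
M.~Bj\"orklund and A.~Gorodnik. Poisson approximation and Weibull asymptotics in the geometry of numbers. \emph{Trans. Amer. Math. Soc.} \textbf{376} (2023).

\bibitem{CD19}
F.~Caravenna and R.~Doney. Local large deviations and the strong renewal theorem. \emph{Electron. J. Probab.} \textbf{24} (2019).

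\bibitem{DF20}
D.~Dolgopyat and B.~Fayad. Deviations of ergodic sums for toral translations II. Boxes. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{132} (2020) 293--352.

\bibitem{DQ}
C.~Dong and Q.~Qiao. Mixing local limit theorems and Edgeworth expansions for algebraic automorphisms and homogeneous flows. arXiv:2612.28054.

\bibitem{EMM98}
A.~Eskin, G.~Margulis and S.~Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math.} \textbf{147} (1998) 93--141.

\bibitem{Gowers01}
W.~T.~Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.} \textbf{11} (2001) 465--588.

\bibitem{GH88}
Y.~Guivarc'h and J.~Hardy. Th\'eor\`emes limites pour une classe de cha\^ines de Markov et applications aux diff\'eomorphismes d'Anosov. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{24} (1988) 73--98.

\bibitem{KM99}
D.~Y.~Kleinbock and G.~A.~Margulis. Logarithm laws for flows on homogeneous spaces. \emph{Invent. Math.} \textbf{138} (1999) 451--494.

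\bibitem{MPT}
I.~Melbourne, F.~P\`ene and D.~Terhesiu. Multivariate stable mixing local limit theorem for intermittent diffeomorphisms and flows. arXiv:2610.15720.

\bibitem{MT22}
I.~Melbourne and D.~Terhesiu. Analytic proof of multivariate stable local large deviations and application to deterministic dynamical systems. \emph{Electron. J. Probab.} \textbf{27} (2022).

\bibitem{Rogers55}
C.~A.~Rogers. Mean values over the space of lattices. \emph{Acta Math.} \textbf{94} (1955) 249--287.

\bibitem{Siegel45}
C.~L.~Siegel. A mean value theorem in geometry of numbers. \emph{Ann. of Math.} \textbf{46} (1945) 340--347.

\bibitem{Stein56}
E.~M.~Stein. Interpolation of linear operators. \emph{Trans. Amer. Math. Soc.} \textbf{83} (1956) 482--492.

\bibitem{Stone65}
C.~Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} \textbf{36} (1965) 546--551.

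\end{thebibliography}

\end{document}
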